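\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\wt}{\widetilde}
\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{^{\downarrow}}

\title{Stably parallelizable manifolds are smooth branched covers of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq5$, we prove that every closed connected stably parallelizable $n$-manifold is a simple cover of $S^n$ branched over a connected, orientable, smoothly embedded submanifold. The degree can be any integer greater than $3n$. The theorem applies to all tori and all exotic spheres. Among manifolds with vanishing second cohomology, it determines exactly which ones cover $S^n$ with orientable smooth branch set. The covers are built from the Barratt--Priddy--Quillen theorem by surgery.
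\end{abstract}

\section{Introduction}

This paper concerns the manifolds which cover $S^n$ with a \emph{smooth submanifold} as branch set (see Definition~\ref{def:cover}). Alexander \cite{Al} proved that every closed oriented PL manifold is a branched cover of a sphere, but his branch set is the codimension two skeleton of a simplex. A smooth branch set can always be found in dimension $3$, by Hilden, Hirsch and Montesinos \cite{Hi,Hr,Mo}, and in dimension $4$, by Iori and Piergallini \cite{IP}.

In higher dimensions, the general results known to us either give obstructions or work up to cobordism. Berstein and Edmonds \cite{BE} showed that $\mathbb{HP}^2$ does not cover $S^8$ with smooth branch set. Brand \cite{Br1} found restrictions on characteristic classes, and Little \cite{Li} showed that $\mathbb{RP}^n$ can occur with orientable branch set only for $n=1,3,7$. Covers up to cobordism were studied by Brand \cite{Br2} and Stong \cite{St}. In dimension $3$, Bais and Kjuchukova \cite{BK} recently studied the cobordism groups of dihedral covers, together with moves that change the cobordism class and keep the total space.

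Our aim is to prescribe the total space up to diffeomorphism. The obstructions above come from the stable tangent bundle, so the basic question is whether every stably parallelizable manifold occurs. To our knowledge, this question is due to Gromov. We answer it affirmatively, with a degree that depends only on the dimension.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected stably parallelizable smooth manifold of dimension $n\geq5$. For every $d>3n$, there is a simple $d$-fold branched cover $M\to S^n$ whose branch set is a connected, orientable, smoothly embedded submanifold.
\end{thm}

\begin{remark}
Every branched cover $T^n\to S^n$ has degree at least $n$ \cite{BE}. The bound in Theorem~\ref{thm:main} therefore has the optimal order of growth.
\end{remark}

\begin{corollary}\label{cor:examples}
In dimensions $n\geq5$, the conclusion of Theorem~\ref{thm:main} holds for $T^n$ and every other compact connected Lie group, for every homotopy sphere, for $\mathbb{RP}^7$, and for some finite cover of every closed hyperbolic manifold.
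\end{corollary}

Theorem~\ref{thm:main} also has a converse for a large class of manifolds, which includes all $2$-connected ones.

\begin{thm}\label{thm:converse}
Let $M$ be a closed connected oriented smooth manifold of dimension $n\geq5$ with $H^2(M;\Z)=0$. Then $M$ is a cover of $S^n$ branched over an orientable smooth submanifold if and only if $M$ is stably parallelizable.
\end{thm}

The proof of Theorem~\ref{thm:main} has three stages. First, we use configurations of points with labels in $M$ to build a finite covering of spaces $\wt Y\to Y$. Through the middle dimension, $Y$ has the homology of a knot exterior in $S^n$, and $\wt Y$ has that of the exterior of a trivial link in $M$. Second, we approximate $Y$ by a manifold. This gives a branched cover whose base and total space differ from $S^n$ and $M$ only in the middle dimension. Third, we correct the base by surgery, and we correct the total space by adding one sheet.

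Several ideas are borrowed. Producing a knot by surgery on a normal generator goes back to Kervaire \cite{Ke}. The use of perfect groups to gain freedom in surgery comes from the work of Hausmann and Vogel \cite{HV} on the plus construction, which builds on the homology surgery of Cappell and Shaneson \cite{CS}. Realizing surgeries by changes of the branch set is the method of Montesinos \cite{Mo}.

\subsection{Paper organization}
Section~\ref{sec:prelim} collects what we need about branched covers and surgery. The three stages occupy Sections~\ref{sec:models}, \ref{sec:approx} and~\ref{sec:middle}. We finish the proof of Theorem~\ref{thm:main} in Section~\ref{sec:proof} and deduce the other two statements in Section~\ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq5$ and $k=\lfloor n/2\rfloor$. Manifolds are smooth and compact, and all except possibly branch sets are oriented. We treat maps as inclusions when forming relative groups. Statements about finite skeleta are meant up to homotopy equivalence.

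\subsection{Branched covers}

\begin{definition}\label{def:cover}
Let $B$ be a closed codimension two submanifold of a closed $n$-manifold $N$. A smooth map $p\colon Z\to N$ is a \emph{$d$-fold cover branched over $B$} if it is a $d$-sheeted covering over $N\setminus B$ and has the form $(t,z)\mapsto(t,z^e)$, with $(t,z)\in\R^{n-2}\times\mathbb C$, near each point of $p^{-1}(B)$. It is \emph{simple} if the monodromy of every meridian of $B$ is a transposition.
\end{definition}

\begin{lemma}[Adding a sheet]\label{lem:sheet}
Let $p\colon Z\to S^n$ be a simple $d$-fold cover branched over $B$. Let $U=U_0\times[-1,1]$ be a codimension zero submanifold of $Z\setminus p^{-1}(B)$ on which $p$ is injective, and let $\rho$ be the reflection of $U$ in the last coordinate. Attach $D^{n+1}$ to $Z\times[0,1]$ along $p\rho\colon U\times\{1\}\to S^n$, and call the new boundary component $Z_U$. Then $Z_U$ is a simple $(d+1)$-fold cover of $S^n$ branched over $B\sqcup p(\partial U_0\times\{0\})$.
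\end{lemma}

\begin{proof}
Slit $Z$ along $U_0\times\{0\}$, slit a copy of $S^n$ along the image of this hypersurface, and glue the sides of the two slits crosswise. The result is
\[(Z\setminus\operatorname{int}U)\cup_{p\rho}(S^n\setminus\operatorname{int}p(U))=Z_U.\]
The map $p$ and the identity of $S^n$ fit together. The resulting map is a local diffeomorphism along the interior of the slit and has the form $(t,z)\mapsto(t,z^2)$ along its edge.
\end{proof}

\begin{remark}\label{rmk:U}
We always obtain $U$ as follows. Take disjoint closed connected $k$-manifolds with product neighbourhoods $\Sigma_j\times D^{n-k}\subset Z\setminus p^{-1}(B)$, such that $p$ is injective on their union. Let $U$ be the boundary connected sum of these neighbourhoods along generic arcs, or a ball if there are none. Then $U_0=\natural_j(\Sigma_j\times D^{n-k-1})$ has connected boundary, and $U$ has a spine of codimension at least $3$.

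Suppose that the $\Sigma_j$ are spheres and that their images form the standard framed unlink in $S^n$. Then $D^{n+1}$ is obtained from a collar on $U$ by attaching handles along the $\Sigma_j\times D^{n-k}$. In this case $Z_U$ is the result of surgery on these framed spheres.
\end{remark}

\subsection{Framed surgery}

A \emph{framed manifold} is one with a trivialization of its stable tangent bundle. We give $S^n$ the framing that extends over $D^{n+1}$. If a connected space $Y$ has finite $\lfloor m/2\rfloor$-skeleton and $m\geq4$, then any map from a framed $m$-manifold to $Y$ can be made $\lfloor m/2\rfloor$-connected by framed surgery in the interior \cite[Proposition~4]{Kre}.

An orientation preserving immersion of $S^k\times D^{n-k}$ in a framed manifold $Z$ is \emph{compatible} if the induced framing extends over $D^{k+1}\times D^{n-k}$. Each class in $\pi_k(Z)$ has a compatible representative, unique up to regular homotopy \cite[Theorem~1.1]{W2}.

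Suppose $n=2k+1$. A generic regular homotopy between framed links of $k$-spheres is an isotopy apart from finitely many \emph{crossing changes}. A crossing change pushes a finger of the link along an arc and through the link at the other end of the arc. Since the link has codimension at least $3$, the result depends up to isotopy only on a sign and on the homotopy class of the arc in $Z$, with ends free to move on the link.

Suppose $n=2k$. Compatible immersions define the intersection form $\lambda$ and the self-intersection form $q$ on $\pi_k(Z)$ \cite[Chapter~5]{W2}. The first takes values in $\Z\pi_1Z$ and satisfies $\lambda(ax,by)=a\lambda(x,y)\bar b$. The second takes values in the quotient of $\Z\pi_1Z$ by the relations $g=(-1)^kg^{-1}$. A family is \emph{isotropic} if $\lambda$ and $q$ vanish on it; it is then represented by disjoint compatible embeddings. Two isotropic families $x,x'$ with $\lambda(x_i,x'_j)=\delta_{ij}$ form a \emph{hyperbolic} family. By the Whitney trick, they are then the factors of disjoint connected summands $S^k\times S^k$. To \emph{stabilize} a map from $Z$ means to add such summands, with compatible factors, mapped trivially.

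For a closed connected framed $n$-manifold $T$, we write $T_c$ for the wedge of $T$ with $c$ circles. The next lemma is standard; see \cite[Section~4]{Kre} and \cite[Chapters~5 and~6]{W2}.

\begin{lemma}\label{lem:stable}
Let $Z\to T_c$ be a $k$-connected map from a closed framed $n$-manifold, framed bordant to the inclusion of $T$. Put $T'=T\,\#\,c(S^1\times S^{n-1})$.
\begin{itemize}
\item[(a)] If $n$ is odd, then $T'$ is obtained from $Z$ by surgery on a compatible link of $k$-spheres which are null-homotopic in $T_c$.
\item[(b)] If $n$ is even, then after stabilization there is a diffeomorphism $Z\cong T'\,\#\,s(S^k\times S^k)$ under which the factors form a hyperbolic basis of $\ker(\pi_kZ\to\pi_kT_c)$.
\end{itemize}
\end{lemma}

\begin{proof}
The collapse $T'\to T_c$ is $(n-1)$-connected and bordant to $T$. Choose a bordism $V$ from $Z$ to $T'$ which is $\lfloor(n+1)/2\rfloor$-connected over $T_c$. By handle trading, $V$ is built on $T'$ with handles of index $k$ and $k+1$.

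In case (a) the pair $(V,T')$ is $k$-connected, so the boundary map of the handle complex is onto. Add spare $(k+1)$-handles by connected sums with $S^{k+1}\times S^{k+1}$. After handle slides, these cancel the $k$-handles. The remaining handles, seen from $Z$, give the link.

In case (b) the middle level of $V$ is obtained from either end by surgery on $(k-1)$-spheres. These die in $T_c$, so they are trivial. Hence the middle level is the connected sum of either end with copies of $S^k\times S^k$, whose second factors are the belt spheres. Since $\pi_k$ of each end maps onto $\pi_kT_c$, we can correct the first factors to be null-homotopic in $T_c$. Adding multiples of the belt spheres then makes the family hyperbolic. Finally, $\pi_kT'\to\pi_kT_c$ is an isomorphism.
\end{proof}

In even dimensions we will cancel summands using homology spheres in place of spheres.

\begin{lemma}\label{lem:cancel}
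Let $n=2k$ and $Z=T\,\#\,s(S^k\times S^k)$. Let $\Sigma_1,\dots,\Sigma_s\subset Z$ be disjoint homology $k$-spheres with trivialized normal bundles. Assume that they lift to the universal cover and represent there the homology classes of the first factors. Perform surgery on some of them, which are standard spheres. Then attach $D^{n+1}$ along any embedding in $S^n$ of a boundary connected sum $U$ of tubular neighbourhoods of the others. The resulting $n$-manifold is diffeomorphic to $T$.
\end{lemma}

\begin{proof}
Stack the trace of these operations on $(T\times[0,1])\,\natural\,s(S^k\times D^{k+1})$. This gives a cobordism $V$ from $T$ to the resulting manifold. The complement of $U$ in $S^n$ is simply connected and $\pi_1U\to\pi_1Z$ is trivial, so both ends have the same fundamental group $\pi$ as $V$. The ball contributes $\Z\pi\otimes C_*(D^{n+1},U)$ to the chain complex of $(V,T)$. As $\operatorname{Wh}(1)=0$, this is simply equivalent to a based free module in degree $k+1$, with one generator for each $\Sigma_j\subset U$. The whole complex is therefore simply equivalent to the identity map of $(\Z\pi)^s$. By duality $V$ is an $s$-cobordism, hence a product.
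\end{proof}

\section{Configuration spaces and models for branched covers}\label{sec:models}

\begin{definition}\label{def:model}
A \emph{model} for $T$ is a connected space $Y$ with a map $\phi\colon Y\to T_c$ and loops $m_1,\dots,m_c$ satisfying the following conditions, where $\Gamma=\pi_1T_c$.
\begin{itemize}
\item[(a)] The map $\phi_*\colon\pi_1Y\to\Gamma$ is onto, and its kernel is the normal closure of a finitely generated perfect subgroup.
\item[(b)] $H_i(T_c,Y;\Z\Gamma)=0$ for $i\leq k+1$.
\item[(c)] The loop $\phi(m_j)$ is freely homotopic to the $j$th circle, and the normal closure of the $m_j$ contains $\ker\phi_*$.
\end{itemize}
\end{definition}

By (a), every finite subset of $\ker\phi_*$ lies in a finitely generated perfect subgroup of $\ker\phi_*$. The goal of this section is the following result.

\begin{proposition}\label{prop:model}
Let $M$ be a closed connected framed $n$-manifold and let $d\geq3n$. There are a space $Y$ with finite $k$-skeleton, a connected $d$-fold covering $\wt Y\to Y$, and a loop $\mu$ in $Y$ whose monodromy is a transposition, with these properties.
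\begin{itemize}
\item[(i)] $Y$ with the loop $\mu$ is a model for $S^n$, and $\wt Y$ with the $d-1$ loops covering $\mu$ is a model for $M$.
\item[(ii)] There is a closed framed $n$-manifold $X\to Y$ which is framed bordant to $S^n$ over $S^n\vee S^1$, and whose induced cover $\wt X$ is framed bordant to $M$ over $M_{d-1}$.
\item[(iii)] Put $G=\pi_1Y$, $H=\pi_1\wt Y$ and $K=\ker(H\to\pi_1M_{d-1})$, and let $\ell\colon G\to\Z$ be induced by $Y\to S^n\vee S^1$. Then $\mu\in H$ and $K\subset\ker\ell$. If $g,g'\in G$ lie outside $H$ and $\ell(g)=\ell(g')$, then $KgK=Kg'K$.
\end{itemize}
\end{proposition}

\subsection{The fibre of the Barratt--Priddy--Quillen map}

Let $W$ be a finite connected based complex. Let $C_d(W)$ be the space of unordered configurations of $d$ points in $\R^\infty$ with labels in $W$. Its fundamental group is $\pi_1W\wr S_d$. Marking one point defines a $d$-fold covering $\wt C_d(W)\simeq W\times C_{d-1}(W)$, where the projection to $W$ is the label of the marked point.

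Let $Q_d(W)$ be the degree $d$ component of $\Omega^\infty\Sigma^\infty W_+$. Its homotopy groups are the framed bordism groups $\Omega_i^{\mathrm{fr}}(W)$, which are finitely generated. The Pontryagin--Thom collapse gives a natural map
\[\tau\colon C_d(W)\longrightarrow Q_d(W).\]
On fundamental groups, $\tau$ is the map to $H_1(W)\times\Z_2$ given by the sum of the labels and the sign. Write $\Delta_d$ for its kernel. Fix a configuration $c_0$ whose labels are all at the base point, and let $F_d(W)$ be the homotopy fibre of $\tau$ over $\tau(c_0)$.

We use two published theorems. The first is the Barratt--Priddy--Quillen--Segal theorem \cite{BP,Se}, in the form provided by \cite{RW}: in the limit $d\to\infty$, the map $\tau$ is a homology isomorphism with all local coefficients from the target. The second is \cite[Theorem~D(i)]{Kra}: for local coefficients on which commutators act trivially, $C_d(W)\to C_{d+1}(W)$ is bijective on $H_i$ for $i\leq(d-2)/3$ and surjective for $i\leq d/3$.

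\begin{lemma}\label{lem:fibre}
Let $d\geq6$.
\begin{itemize}
\item[(a)] $\wt H_i(F_d(W);\Z)=0$ for $i\leq d/3-1$.
\item[(b)] $F_d(W)$ has finite $(d-2)$-skeleton.
\item[(c)] The group $\pi_1F_d(W)$ is finitely generated and perfect. It is normally generated by any element with nontrivial image in $S_d$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $\pi_1Q_d(W)$ is abelian, the two theorems show that $H_i(Q_d(W),C_d(W))$ vanishes for $i\leq d/3$ with all local coefficients. Pull back to the universal cover of $Q_d(W)$ and apply the Serre spectral sequence.

(b) This is a finiteness property of Stallings--Bieri type. Let $\widehat C$ be the cover of $C_d(W)$ with group $\Delta_d$. The fibre of $F_d(W)\to\widehat C$ is a connected loop space with finitely generated homotopy groups, so it has finite skeleta. The space $\widehat C$ fibres over $BA_d$. The fibre is a finite cover of the covering $O\to W^d$ defined by the sum map to $\Z^b=H_1(W)/\mathrm{torsion}$. It thus suffices to show that $O$ has finite $(d-2)$-skeleton.

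Choose a based map $\theta\colon W\to\R^b/\Z^b$ inducing the quotient map. The sum of the values of $\theta$ on the $d$ coordinates lifts to a proper map $h\colon O\to\R^b$. Let $P$ be the $(d-1)$-skeleton of a triangulation of $W^d$. Using stars of barycentres, cover $P$ by the interiors of $P_1,\dots,P_d$, where each $P_i$ is a disjoint union of contractible subpolyhedra. Let $\varphi_i$ be a subordinate partition of unity. Homotope $P\to W^d$ so that its $i$th coordinate is the base point on $P_i$. Lifting this homotopy deforms the inclusion of $O^{(d-1)}$ to a map $f\colon O^{(d-1)}\to O$.

On each component $D$ of the preimage of $P_i$, the map $hf$ is uniformly close to some $v_D\in\Z^b$. Choose a based loop $\gamma_D$ in $W$ such that the lift of $\theta\gamma_D$ stays uniformly close to the path $t\mapsto-tv_D$. Deform $f$ by replacing its $i$th coordinate on $D$ with $\gamma_D(t\varphi_i)$, for all $i$ and $D$ at once. Since $\sum\varphi_i=1$, the composite with $h$ is bounded at time $t=1$.

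Thus $O^{(d-1)}\to O$ factors up to homotopy through a finite complex. The $(d-2)$nd Postnikov stage of $O$ is then a homotopy retract of that of a finite complex. A space dominated by a complex with finite $j$-skeleton has finite $j$-skeleton \cite[Theorem~A]{W1}. So this Postnikov stage has finite $(d-2)$-skeleton, and hence so does $O$.

(c) The first assertion follows from (a) and (b). The group is an extension of $\Delta_d$ by an abelian group, and $\Delta_d=\Delta'\rtimes A_d$, where $\Delta'\subset(\pi_1W)^d$ is generated by elements with at most two nontrivial coordinates. A normal subgroup with nontrivial image in $A_d$ maps onto $A_d$. It can therefore conjugate any one of these generators so that its support misses that of any other. Modulo this normal subgroup, $\Delta_d$ becomes abelian. The corresponding quotient of $\pi_1F_d(W)$ is solvable and perfect, hence trivial.
\end{proof}

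\subsection{Construction of the models}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $W$ be the wedge of $M$ with circles $z_3,\dots,z_d$. Choose $\xi\colon S^n\to Q_d(W)$, based at $\tau(c_0)$, representing $[M]\in\Omega_n^{\mathrm{fr}}(W)$. Let $Y_0$ be the homotopy pullback of $\xi$ and $\tau$, and let $\wt Y_0$ be the cover induced from $\wt C_d(W)$.

The map $Y_0\to S^n$ has fibre $F_d(W)$. Since $\wt C_d(W)\simeq W\times C_{d-1}(W)$, the homotopy fibre of the label map $\wt Y_0\to W$ fibres over $S^n$ with fibre $F_{d-1}(W)$. Lemma~\ref{lem:fibre}(a) gives
\begin{equation}\label{eq:acyclic}
H_i(S^n,Y_0)=0\quad(i\leq n),\qquad H_i(W,\wt Y_0)=0\quad(i\leq n-1),
\end{equation}
the latter with any local coefficients on $W$. Moreover $G_1=\pi_1Y_0$ equals $\pi_1F_d(W)$, and the kernel $K_1$ of $\pi_1\wt Y_0\to\pi_1W$ is a quotient of $\pi_1F_{d-1}(W)$. We number the points of $c_0$ and base all covers on sheet $d$.

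Let $\gamma$ be a loop at $c_0$ which exchanges points $1$ and $2$. Along $\gamma$, let the label of point $1$ traverse $z_3$, that of point $2$ stay constant, and that of point $j\geq3$ traverse $z_j$. Put $F=F_d(\mathrm{pt})$, and let $i_0\colon F\to F_d(W)\subset Y_0$ be the natural map. A point of $F_d(W)$ is a configuration $c$ with a path from $\tau(c)$ to $\tau(c_0)$. Appending $\tau\gamma$ to this path turns $i_0$ into a second map $i_1$. Define
\[Y=Y_0\cup_{i_0,i_1}(F\times[0,1]).\]
By Lemma~\ref{lem:fibre}(b), $Y$ has finite $k$-skeleton.

The maps $i_0$ and $i_1$ have the same projection to $C_d(W)$, so the covering extends to $\wt Y=\wt Y_0\cup(\wt F\times[0,1])$, where $\wt F\simeq F_{d-1}(\mathrm{pt})$. Sending the cylinders around a new circle $z_0$ gives maps
\[Y\longrightarrow S^n\vee S^1,\qquad \wt Y\longrightarrow W\vee S^1=M_{d-1}.\]
The loop $\gamma$ lifts tautologically to a path from $i_1(*)$ to $i_0(*)$. Let $\mu$ be the segment $\{*\}\times[0,1]$ followed by this path. Its monodromy is $(12)$, and the loops covering it map to
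\[z_0z_3z_0,\quad z_0z_3,\quad z_0z_4,\quad\dots,\quad z_0z_d.\]
These words form a basis of the free group on $z_0,z_3,\dots,z_d$. We use this basis as the system of circles in Definition~\ref{def:model}.

\emph{Property (i).} Condition (b) follows from \eqref{eq:acyclic}, from Lemma~\ref{lem:fibre}(a) for $F$ and $\wt F$, and from the Mayer--Vietoris sequence. By van Kampen's theorem, $G$ is generated by $G_1$ and $\mu$, subject to one relation $\mu^{-1}a\mu=a'$ for each element of $\pi_1F$. Here $a,a'\in G_1$ are its images under $i_0$ and $i_1$, and their permutations are conjugate by $(12)$. Likewise $H$ is generated by $\pi_1\wt Y_0$ and $\mu$, with the relations coming from $\pi_1\wt F$, for which $a,a'\in K_1$. Hence $\ker\ell$ and $K$ are the normal closures of the images of $G_1$ and $K_1$ respectively. This is condition (a).

Choose a relation in which $a$ has permutation $(134)$. Killing $\mu$ kills $a^{-1}a'\in K_1$, whose permutation is nontrivial. By Lemma~\ref{lem:fibre}(c), it kills $G_1$ in $G$ and $K_1$ in $H$. This is condition (c).

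\emph{Property (ii).} By \eqref{eq:acyclic}, the map $\Omega_n^{\mathrm{fr}}(Y_0)\to\Omega_n^{\mathrm{fr}}(S^n)$ is onto. Choose $X\to Y_0$ mapping to the class of the identity. The evaluation map $\Sigma^\infty Q_d(W)_+\to\Sigma^\infty W_+$ induces a homomorphism $\Omega_n^{\mathrm{fr}}(Q_d(W))\to\Omega_n^{\mathrm{fr}}(W)$, which sends $[S^n,\xi]$ to $[M]$. It sends $[X]$ to $[\wt X]$, because the adjoint of $\tau$ is the transfer followed by the label map \cite{KP}. Since $[X]=[S^n,\xi]$, we get $[\wt X]=[M]$.

\emph{Property (iii).} The first two assertions hold by construction. For $g\in G$, lift $g$ starting on sheet $d$. The coset $Kg$ is determined by the sheet where the lift ends and by the image of the lift in $\Gamma=\pi_1W*\langle z_0\rangle$. The exponent sum of $z_0$ in this image is $\ell(g)$.

The group $K_1$ maps onto $\Delta_{d-1}$, which is transitive on the sheets other than $d$. So we may assume that the lifts of $g$ and $g'$ end on sheet $3$. It remains to find an element of $K$ whose lift from sheet $3$ is closed and has a prescribed image in $\Gamma$ of exponent sum zero. Elements of $K_1$ realize all of $\pi_1W$. Their conjugates by powers of $\mu$ realize the subgroups $(z_0z_3)^i\,\pi_1W\,(z_0z_3)^{-i}$. These generate the subgroup of exponent sum zero.
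\end{proof}

\section{Approximating the models by manifolds}\label{sec:approx}

\begin{proposition}\label{prop:approx}
Let $Y$ be a model for $T$. Let $X\to Y$ be a $k$-connected map from a closed framed $n$-manifold which is framed bordant to $T$ over $T_c$. Represent the loops $m_j$ by disjoint circles in $X$, with any normal framings. Let $E$ be their exterior, let $\bar X\supset E$ be the result of surgery on them, and put $\Pi=\ker(\pi_kE\to\pi_kY)$.
\begin{itemize}
\item[(a)] If $n$ is odd, then $T$ is obtained from $\bar X$ by surgery on a compatible link in $E$ whose components represent elements of $\Pi$.
\item[(b)] If $n$ is even, the following holds after sufficiently many stabilizations of $X$. There is an equivariant surjection from $\Pi$ to a quadratic $\Z\Gamma$-module $\HH$ which preserves $\lambda$ and $q$, with coefficients reduced to $\Z\Gamma$. The map $\Pi\to\pi_k\bar X$ factors through $\HH$. It takes a hyperbolic basis of $\HH$ to the factors in a decomposition $\bar X\cong T\,\#\,s(S^k\times S^k)$.
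\end{itemize}
\end{proposition}

\begin{proof}
Twist the framing of $X$ by a map $X\to T_c\to\bigvee S^1\to SO$ so that it extends over the trace of the surgeries. The same twist applies to the bordism to $T$ and is trivial on $T$. It does not affect which framed $k$-spheres are compatible.

By general position $\pi_kE=\pi_kX$. By Definition~\ref{def:model}(b) and the Hurewicz theorem, $H_i(T_c,X;\Z\Gamma)$ vanishes for $i\leq k$, and
\begin{equation}\label{eq:onto}
\pi_{k+1}(Y,X)\longrightarrow H_{k+1}(T_c,X;\Z\Gamma)
\end{equation}
is onto. The same statements follow with coefficients in $\Z\pi$, where $\pi=\pi_1T$.

Up to homotopy, the trace of the surgeries is $X$ with $2$-cells attached along the $m_j$. Attaching the corresponding cells to $T_c$ gives $T$. We obtain a map $\bar X\to T$ which is framed bordant to the identity. It is an isomorphism on $\pi_1$ by Definition~\ref{def:model}(c). The inclusion of $\bar X$ in the trace is $(n-2)$-connected and $k+1\leq n-2$, so
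\[H_i(T,\bar X;\Z\pi)\cong H_i(T_c,X;\Z\pi)\qquad(i\leq k+1).\]
Hence $\bar X\to T$ is $k$-connected, and $\Pi$ maps onto $\bar\HH=\ker(\pi_k\bar X\to\pi_kT)$.

(a) Lemma~\ref{lem:stable}(a) provides a suitable link in $\bar X$. It is homotopic to a compatible link in $E$ with components in $\Pi$. Up to isotopy, the former is obtained from the latter by successive crossing changes. The guiding arcs can be pushed off the belt spheres of the surgeries, which have codimension two. All the crossing changes can therefore be made in $E$.

(b) We perform the plus construction on $X$. A finitely generated perfect group is a quotient of the fundamental group of a finite acyclic $2$-complex: use one relation for each generator, expressing it as a product of commutators. So there is an acyclic $2$-handlebody $A\subset X$ of codimension zero whose fundamental group normally generates $\ker\phi_*$. It is parallelizable, so it embeds in $S^n$ by immersion theory and general position.

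Form $V=(X\times[0,1])\cup_AD^{n+1}$, with new boundary component $X^+$. As $A$ is acyclic and $\pi_1A\to\Gamma$ is trivial, the framing and the map to $T_c$ extend over $V$. We have $\pi_1X^+=\pi_1V=\Gamma$ and $H_*(V,X;\Z\Gamma)=0$. By duality, $X^+\to V$ is a homotopy equivalence. It follows that $X^+\to T_c$ is $k$-connected.

Put $\HH=\ker(\pi_kX^+\to\pi_kT_c)$. By \eqref{eq:onto}, $\Pi$ maps onto $\HH$. This map preserves the forms, since immersed $k$-spheres can be moved off $A$. After stabilization, Lemma~\ref{lem:stable}(b) gives a hyperbolic basis of $\HH$. It also gives a decomposition $\bar X\cong T\,\#\,s(S^k\times S^k)$ whose factors form a hyperbolic basis of $\bar\HH$.

An element of $\Pi$ which dies in $\HH$ pairs trivially with all of $\bar\HH$, so it dies in $\bar\HH$. We obtain a surjection $\HH\to\bar\HH$, which takes hyperbolic bases to hyperbolic bases. Any two hyperbolic bases of $\bar\HH$ differ by an isometry over $\Z\pi$. Since $\Z\pi$ is a retract of $\Z\Gamma$, this isometry lifts to $\HH$. We can thus match the two bases.
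\end{proof}

Now take the data of Proposition~\ref{prop:model} and make $X\to Y$ $k$-connected by framed surgery. Property (ii) is preserved. Represent $\mu$ by a circle in $X$, framed so that the framing of $X$ extends over the surgery, and let $E$ be its exterior. Let $N$ be the result of surgery on this circle. Let $Z$ be the result of surgery on the $d-1$ framed circles above it in $\wt X$. The covering $\wt E\to E$ extends to a simple $d$-fold branched cover
\begin{equation}\label{eq:cover}
p\colon Z\longrightarrow N.
\end{equation}
Its branch set is the belt sphere $L\cong S^{n-2}$, with meridian $\mu$. Proposition~\ref{prop:approx} applies to $N$ with $T=S^n$ and to $Z$ with $T=M$. The group $\Pi\subset\pi_kE=\pi_k\wt E$ is the same in both cases.

\section{Surgery in the middle dimension}\label{sec:middle}

In this section we modify the cover \eqref{eq:cover} to prove the following.

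\begin{proposition}\label{prop:middle}
Let $M$ be a closed connected framed $n$-manifold and let $d\geq3n$. There are a connected simple $d$-fold cover $p\colon Z\to S^n$ with connected orientable branch set, and a submanifold $U\subset Z$ as in Remark~\ref{rmk:U}, such that $Z_U\cong M$.
\end{proposition}

\subsection{Odd dimensions}

\begin{proof}[Proof of Proposition~\ref{prop:middle} for $n=2k+1$]
Apply Proposition~\ref{prop:approx}(a) to $N$, and perform the resulting surgeries on $X$. They are framed surgeries over $Y$. Their trace is obtained from either end by attaching $(k+1)$-cells, so $X\to Y$ remains $k$-connected. We may therefore assume that $N=S^n$.

Next apply Proposition~\ref{prop:approx}(a) to $Z$. We get a compatible link $\Lambda\subset\wt E$ on which surgery produces $M$. By general position, $p$ embeds $\Lambda$. The framed link $p(\Lambda)$ is compatible with a framing of $S^n$, so finitely many crossing changes turn it into the standard framed unlink.

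Since $S^n$ is simply connected, each crossing change can be made along any arc with the given ends. Choose an arc in $E$ whose lift starting on $\Lambda$ does not end on $\Lambda$. This is possible because $\wt E$ is connected and $d>1$. Such a crossing change lifts to an \emph{isotopy} of the framed link $\Lambda$. Hence, after an isotopy of $\Lambda$, its image is the standard framed unlink. Remark~\ref{rmk:U} completes the proof.
\end{proof}

\subsection{Even dimensions}

Let $n=2k$, so that $k\geq3$. An embedded $k$-sphere in $Z$ now projects with double points. We remove them by enlarging the fundamental group of the sphere.

We keep the notation of Proposition~\ref{prop:model}(iii) and put $\Gamma=H/K$. Let $\lambda\dn,q\dn$ be the reductions of $\lambda,q$ under $\ell\colon\Z G\to\Z[\Z]$. Let $\lambda\up,q\up$ be obtained by discarding the terms outside $H$ and reducing modulo $K$. The latter are the forms of the $d$-fold cover, with coefficients in $\Z\Gamma$.

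\begin{lemma}\label{lem:whitney}
Let $E'$ be a framed $n$-manifold with fundamental group $G$. Let $\alpha_i\subset E'$ be finitely many disjoint embedded $k$-spheres, and let $\beta_j\in\pi_kE'$ be finitely many classes. Suppose that $\lambda\up,q\up,\lambda\dn,q\dn$ vanish on the family $(\beta_j)$, and that $\lambda\up(g\alpha_i,\beta_j)=0$ for all $g\in G$ and all $i,j$. Then there are disjoint homology $k$-spheres $\Sigma_j\subset E'\setminus\bigcup\alpha_i$, with trivial normal bundles, which lift to the cover with group $K$ and are homologous there to the $\beta_j$.
\end{lemma}

\begin{proof}
Represent the $\beta_j$ by generic compatible immersions. By Proposition~\ref{prop:model}(iii),
\[K\backslash G/K=\Gamma\sqcup\Z,\]
where the double cosets outside $H$ are indexed by $\ell$. Consider the image of $\lambda(\beta_i,\beta_j)$ in $\Z[K\backslash G/K]$. Its first component vanishes because $\lambda\up$ does, and then its second vanishes because $\lambda\dn$ does. The same argument applies to $q(\beta_j)$, modulo the relations $g=(-1)^kg^{-1}$. The last hypothesis says that $\lambda(\alpha_i,\beta_j)$ vanishes in $\Z[G/K]$.

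All double points can therefore be arranged in pairs with opposite signs and with group elements $g$ and $\kappa g\kappa'$, where $\kappa,\kappa'\in K$. For a point on $\alpha_i$ we may take $\kappa=1$. For a self-intersection we are free to choose the order of the two branches. Let $P\subset K$ be a finitely generated perfect subgroup containing all these $\kappa$ and $\kappa'$.

Choose an acyclic $(k+1)$-dimensional $2$-handlebody $V$ with a surjection $\pi_1V\to P$. Then $V$ is parallelizable, $\partial V$ is a homology sphere, and $\pi_1\partial V\to\pi_1V$ is onto. Immerse one copy of $V\times D^{k-1}$ in $E'$ for each $j$, inducing the given map to $P$. The spines have dimension $2$ and $k+2<n$. So we may take these copies to be embedded, and disjoint from each other and from all the spheres.

Let $\Sigma_j$ be the connected sum of $\beta_j$ with the $j$th copy of $\partial V$, formed along their base paths. It has trivial normal bundle and the required homology class, and no double points have been added. Its fundamental group maps onto $P$. For each pair of double points, we can now choose the two Whitney arcs so that their union is null-homotopic in $E'$. Since $k\geq3$, the Whitney trick removes all the pairs.
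\end{proof}

We also need a way to add summands to the total space without changing the base.

\begin{example}\label{ex:standard}
View $S^n$ as the unit sphere in $\R^k\times\R^k\times\R$, with coordinates $(x,y,t)$. Let
\[B_*=\{|x|=|y|,\ t=0\}\cong S^{k-1}\times S^{k-1},\qquad \sigma=\{y=0\},\qquad\sigma'=\{x=0\}.\]
The quotient of $S^n$ by $O(k)\times O(k)$ is a bigon. The spheres $\sigma,\sigma'$ lie over its sides, and $B_*$ lies over an interior point. Thus $S^n\setminus B_*$ deformation retracts to $\sigma\cup\sigma'$. Its fundamental group is infinite cyclic, generated by a meridian $\mu$. With suitable orientations and base paths, $\lambda(\sigma,\sigma')=1-\mu$.

The double cover branched over $B_*$ is $S^k\times S^k$, with the involution that reflects both factors. Each of $\sigma,\sigma'$ lifts to two parallel copies of a factor.
\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:middle} for $n=2k$]
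Stabilize $X$ so that Proposition~\ref{prop:approx}(b) holds for both $N$ and $Z$. Call the resulting modules $\HH\dn$ and $\HH\up$. Put $J=\ker(\Z G\to\Z[\Z])$.

\medskip
\noindent\textbf{Step 1: spheres for surgery on the base.}
Choose a column $a$ of elements of $\Pi$ lifting the first half of the hyperbolic basis of $\HH\dn$. There is a matrix $\Psi$ over $J$ with
\[\lambda(a,a)=\Psi+(-1)^k\Psi^*,\qquad q(a_i)=\Psi_{ii}.\]
Its entries lie in $I\cdot\Z G$, where $I$ is the augmentation ideal of some perfect subgroup $\langle y_1,\dots,y_m\rangle\subset\ker\ell$. Let $A$ be the block diagonal matrix with one block $(y_1-1,\dots,y_m-1)$ for each $a_i$. Since $I=I^2$, we can write $\Psi=AD$ and $A=AC$, with $C$ a square matrix over $I$. Replacing $D$ by $CD$, we may assume that $D$ has entries in $J$.

Stabilize $X$ once for each column of $A$. This gives new isotropic families $f,f'$ in $\Pi$ with $\lambda(f',f)=1$. Put
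\[\alpha=\begin{pmatrix}a+Af'-D^*f\\(1-C^*)f\end{pmatrix}.\]
The forms $\lambda$ and $q$ on this family are given, in the same way as above, by the matrix
\[\begin{pmatrix}\Psi-AD&A(1-C)\\0&0\end{pmatrix}=0.\]
So $\alpha=(\alpha_1,\dots,\alpha_r)$ is isotropic over $\Z G$. Modulo $J$ it equals $(a,f)$, the first half of the hyperbolic basis of the stabilized module $\HH\dn$.

\medskip
\noindent\textbf{Step 2: enlarging the branch set.}
Take the connected sum of the pair $(N,L)$ with copies of $(S^n,B_*)$, whose number will be fixed below. The new branch set is connected and orientable. Its exterior $E'$ contains a copy of $E$ and has the same fundamental group $G$. Outside $E$ it contains pairs of spheres $\sigma_j,\sigma'_j$ with $\lambda(\sigma_j,\sigma'_j)=1-\mu$. The total space, still called $Z$, gains one summand $S^k\times S^k$ for each $j$. On the two ramified sheets, $\sigma_j$ and $\sigma'_j$ lift to the factors of this summand. Their other lifts lie in balls.

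Since $\mu\in H$, the group $\ker\ell$ is transitive on the sheets. Choose $g\in\ker\ell$ with $g\mu g^{-1}\notin H$, and set
\[e_j=(g-1)\sigma_j,\qquad e'_j=g\sigma'_j.\]
Of the four terms of $\lambda(e_j,e'_j)=(g-1)(1-\mu)g^{-1}$, only $1$ lies in $H$. Thus $e,e'$ is a hyperbolic family for $\lambda\up,q\up$, and it represents the new factors of $Z$. Form the direct sums
\[\Pi'=\Pi\oplus\bigoplus_j(\Z H\,e_j\oplus\Z H\,e'_j),\qquad
\HH=\HH\up\oplus\bigoplus_j(\Z\Gamma\,e_j\oplus\Z\Gamma\,e'_j).\]
The group $\Pi'$ maps to $\pi_kE'$ and onto $\HH$. The evident hyperbolic basis of $\HH$ represents the factors in a decomposition $Z\cong M\,\#\,s(S^k\times S^k)$.

\medskip
\noindent\textbf{Step 3: making the lifts of the spheres unimodular.}
We will choose $\alpha'_i=\alpha_i+\sum_ju_{ij}\sigma_j$, with $u_{ij}\in J$, so that the map
\[\Phi\colon\Pi'\longrightarrow\Z[G/K]^r,\qquad y\longmapsto\bigl(\lambda(\alpha'_i,y)\,K\bigr)_i\]
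is onto. The image of $\Phi$ is a right $\Z\Gamma$-submodule, and the restriction of $\Phi$ to $\Pi$ does not depend on the $u_{ij}$.

Call $\ell$ the \emph{level} on $G/K$, and call the fibres of $G/K\to G/H$ the \emph{sheets}. Every sheet has points of every level. Proposition~\ref{prop:model}(iii) says that the stabilizer of a point is transitive on the points of a given level outside its sheet. The points $\omega=g^{-1}K$ and $\mu\omega$ lie on different sheets. So there is $w\in\ker\ell$ which fixes $\mu\omega$ and moves $\omega$ to another sheet. If $u_{ij}=h(1-w)$ with $h\in G$, then the $i$th coordinate of $\Phi(e'_j)$ is
\[h(1-w)(1-\mu)\omega=h\omega-hw\omega.\]
By transitivity, every difference of two points of equal level on different sheets has this form. Such differences generate the kernel $\mathcal D$ of $\Z[G/K]\to\Z[\Z]$.

The $\alpha_i$ have duals in $\HH\dn$, so $\Phi(\Pi)+\mathcal D^r=\Z[G/K]^r$. This module is finitely generated over $\Z\Gamma$. It is therefore generated by $\Phi(\Pi)$ and finitely many of the above differences, each placed in a single coordinate. Use one index $j$ for each of them, and let all other $u_{ij}$ be zero. Then $\Phi$ is onto.

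The family $\alpha'$ is still isotropic over $\Z G$, and we represent it by disjoint framed spheres in $E'$. Let $g_1,\dots,g_d$ represent $H\backslash G$. The lifts of these spheres to $Z$ represent the classes $g_l\alpha'_i$. Define $v_{il}\in\HH$ by
\[\lambda(v_{il},y)=\lambda\up(g_l\alpha'_i,y)\qquad\text{for all }y\in\HH.\]
Then $v_{il}$ is the class of $g_l\alpha_i$ plus a combination of the $e_j$, so the family $v$ is isotropic. The elements $v_{il}$ and $g_l\alpha'_i$ have the same image in $\pi_kZ$, since both lie in the span of the factors and have the same intersections with them.

Under $\Z[G/K]=\bigoplus_lg_l^{-1}\Z\Gamma$, the coordinates of $\Phi$ are the pairings with the $v_{il}$. As $\Phi$ is onto, $v$ has a dual family $v'$ in $\HH$. After adding combinations of the $v_{il}$ to $v'$, the family $v,v'$ is hyperbolic.

\medskip
\noindent\textbf{Step 4: completing the basis.}
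Use $rd$ further copies of $B_*$, with $u_{ij}=0$, and write $\epsilon,\epsilon'$ for the corresponding classes $e_j,e'_j$. Let $\Theta$ be the isometry of $\HH$ which exchanges $(v,v')$ with $(\epsilon,\epsilon')$ and fixes their orthogonal complement. These two families give two disjoint connected summands of $Z$, each a sum of $rd$ copies of $S^k\times S^k$. A diffeomorphism which exchanges the two summands induces $\Theta$ on the image of $\HH$.

Applying $\Theta$ to the first half of the basis of $\HH$ gives $v$ together with other classes, which we lift to elements $\beta_j\in\Pi'$. By the previous paragraph, the images of $v$ and $\beta$ are the first factors in a decomposition $Z\cong M\,\#\,s(S^k\times S^k)$. The forms $\lambda\up,q\up$ vanish on $\beta$, and $\Phi(\beta_j)=0$.

We claim that $\lambda\dn,q\dn$ also vanish on $\beta$. Modulo $J$, the classes $e_i$ vanish and $\alpha'_i$ equals $\alpha_i$. Hence $\Phi(\beta_j)=0$ implies that the $\Pi$-component of $\beta_j$ is orthogonal to all the $\alpha_i$ in $\HH\dn$. Since these form half of a hyperbolic basis, that component lies in their span. The $\alpha_i$ and the $\sigma'_j$ together form an isotropic family, and the claim follows.

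\medskip
\noindent\textbf{Step 5: surgery.}
Lemma~\ref{lem:whitney} gives disjoint homology spheres $\Sigma_j\subset E'\setminus\bigcup\alpha'_i$ representing the $\beta_j$. Perform surgery on the $\alpha'_i$ in $N$ and on all their lifts in $Z$. This yields a new simple branched cover with the same branch set. In $N$ the $\sigma_j$ are null-homotopic, so the new base is $S^n$ by Step~1 and Lemma~\ref{lem:cancel}. Form $U$ as in Remark~\ref{rmk:U} from the lifts of the $\Sigma_j$ which represent the $\beta_j$. By Step~4 and Lemma~\ref{lem:cancel}, attaching $D^{n+1}$ along $U$ turns the new total space into $M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Proposition~\ref{prop:middle} and Lemma~\ref{lem:sheet} already give a simple cover $M\to S^n$ of any degree $d>3n$, branched over an orientable submanifold with two components. It remains to join the components.

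\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:middle} to $M'=M\,\#\,(S^1\times S^{n-1})$, with $d-1$ sheets. Let $p\colon Z\to S^n$ and $U$ be the result, and let $B_0$ be the branch set of $p$. Lemma~\ref{lem:sheet} gives a simple $d$-fold cover $M'\to S^n$ branched over $B_0\sqcup B_1$, where $B_1$ is the image of the edge of the slit. Both $B_0$ and $B_1$ are connected and orientable. The new sheet $S^n\setminus p(U)$ is simply connected. Put $O=S^n\setminus(B_0\cup p(U))$. By general position, $p^{-1}(O)$ is connected and its fundamental group maps onto $\pi_1M'$.

We construct an arc from $B_0$ to $B_1$, following the two lifts which start at a common point over $B_0$. First run through $O$ so as to bring the first lift to the slit, and cross the slit. The first lift is now in the new sheet, and the second is in $p^{-1}(O)$. Then run through $O$ so as to bring the second lift to the edge of the slit, where the two lifts meet again.

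Together the two lifts form a loop in $M'$. On the last leg, the second lift can be any path in $p^{-1}(O)$ with the given ends, while the first stays in the new sheet. We can therefore arrange that the loop is freely homotopic to $S^1\times\mathrm{pt}$. By general position the arc is embedded, and the loop is then a circle isotopic to $S^1\times\mathrm{pt}$.

Tube $B_0$ to $B_1$ along the arc. In a ball around the arc, this replaces two discs $S^0\times D^{n-2}$ of the branch set by $D^1\times S^{n-3}$. On the two ramified sheets it replaces $S^1\times D^{n-1}$ by $D^2\times S^{n-2}$, as in the Montesinos trick, and the other sheets are unchanged. So the total space changes by surgery on $S^1\times\mathrm{pt}$, which gives $M$ for either framing. The new cover is simple of degree $d$, and its branch set $B_0\,\#\,B_1$ is connected and orientable.
\end{proof}

\section{Manifolds branched over orientable submanifolds}\label{sec:apps}

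\begin{proof}[Proof of Theorem~\ref{thm:converse}]
One implication is Theorem~\ref{thm:main}. The other follows from the known description of the tangent bundle of a branched cover (compare \cite{Br1}), which we recall.

Let $p\colon M\to S^n$ have orientable branch set. For $e\geq2$, let $R_e\subset M$ be the submanifold where the local degree is $e$. Its normal bundle is oriented, so $R_e$ is the transverse zero set of a section $s_e$ of a complex line bundle $\mathcal L_e$ on $M$. The differential $dp\colon TM\to p^*TS^n$ is an isomorphism away from the $R_e$. Near $R_e$ it is, up to homotopy, the sum of an isomorphism and the map $\mathcal L_e\to\mathcal L_e^{\otimes e}$ given by multiplication by $s_e^{e-1}$. Comparing difference classes gives
\[[TM]-p^*[TS^n]=\sum_e\bigl([\mathcal L_e]-[\mathcal L_e^{\otimes e}]\bigr)\in KO(M).\]
If $H^2(M;\Z)=0$, then every $\mathcal L_e$ is trivial, and $TM$ is stably trivial.
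\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Lie groups and $\mathbb{RP}^7$ are parallelizable. Homotopy spheres are stably parallelizable \cite[Theorem~3.1]{KM}. Every closed hyperbolic manifold has a stably parallelizable finite cover, by the theorem of Deligne and Sullivan; see \cite{Su}. Theorem~\ref{thm:main} applies in each case.
\end{proof}

\begin{thebibliography}{Kra}
\bibitem[Al]{Al} J. W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920).
\bibitem[BK]{BK} V. Bais and A. Kjuchukova, \emph{Cobordism groups of dihedral branched covers}, arXiv preprint, August 2026.
\bibitem[BP]{BP} M. Barratt and S. Priddy, \emph{On the homology of non-connected monoids and their associated groups}, Comment. Math. Helv. 47 (1972).
\bibitem[BE]{BE} I. Berstein and A. L. Edmonds, \emph{The degree and branch set of a branched covering}, Invent. Math. 45 (1978).
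\bibitem[Br1]{Br1} N. Brand, \emph{Necessary conditions for the existence of branched coverings}, Invent. Math. 54 (1979).
\bibitem[Br2]{Br2} N. Brand, \emph{Classifying spaces for branched coverings}, Indiana Univ. Math. J. 29 (1980).
\bibitem[CS]{CS} S. E. Cappell and J. L. Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. 99 (1974).
\bibitem[HV]{HV} J.-C. Hausmann and P. Vogel, \emph{The plus construction and lifting maps from high dimensional manifolds}, Proc. Sympos. Pure Math. 32, Part 1 (1978).
\bibitem[Hi]{Hi} H. M. Hilden, \emph{Three-fold branched coverings of $S^3$}, Amer. J. Math. 98 (1976).
\bibitem[Hr]{Hr} U. Hirsch, \emph{\"Uber offene Abbildungen auf die $3$-Sph\"are}, Math. Z. 140 (1974).
\bibitem[IP]{IP} M. Iori and R. Piergallini, \emph{$4$-manifolds as covers of the $4$-sphere branched over non-singular surfaces}, Geom. Topol. 6 (2002).
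\bibitem[KP]{KP} D. S. Kahn and S. B. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972).
\bibitem[Ke]{Ke} M. Kervaire, \emph{On higher dimensional knots}, in Differential and Combinatorial Topology, Princeton Univ. Press, 1965.
\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem[Kra]{Kra} M. Krannich, \emph{Homological stability of topological moduli spaces}, Geom. Topol. 23 (2019).
\bibitem[Kre]{Kre} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[Li]{Li} R. D. Little, \emph{Projective space as a branched covering of the sphere with orientable branch set}, Pacific J. Math. 114 (1984).
\bibitem[Mo]{Mo} J. M. Montesinos, \emph{Three-manifolds as $3$-fold branched covers of $S^3$}, Quart. J. Math. Oxford 27 (1976).
\bibitem[RW]{RW} O. Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. 64 (2013).
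\bibitem[Se]{Se} G. Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. 21 (1973).
\bibitem[St]{St} R. E. Stong, \emph{Branched coverings I}, Trans. Amer. Math. Soc. 276 (1983).
\bibitem[Su]{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press, 1979.
\bibitem[W1]{W1} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965).
\bibitem[W2]{W2} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, 2nd ed., Amer. Math. Soc., 1999.
\end{thebibliography}

\end{document}
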